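\documentclass[english,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\M{\mathbf{M}}
\def\n{\mathbf{n}}
\def\m{\mathfrak{m}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\ct{\mathrm{ct}}
\def\wh{\widehat}
\def\wt{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{Two holes growing at different speeds:\\ The scaling limit of competition on random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We let two infections with arbitrary rates compete for the faces of a random planar triangulation. We obtain an exact formula for the joint law of the sizes of the two territories and of the times at which the successive edges of their interface are crossed. We then derive the scaling limit of this law, for uniform triangulations of the sphere and for Boltzmann triangulations of the annulus. The limit is described by a Brownian loop carrying two forests of Brownian snakes, and extends to all speeds the description of the Voronoi cells of two points in the Brownian sphere. The proofs use peeling in place of bijections with labelled maps.
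\end{abstract}

\tableofcontents

\section{Introduction}

Most of what can be computed about the metric of the Brownian sphere \cite{LG13,Mie13} comes from following the growth of one ball. Two balls can also be followed, as long as they do not meet. Indeed, Le Gall and Metz-Donnadieu \cite{LGMD} prove that two disjoint hulls with arbitrary radii, centered at the distinguished points of the Brownian sphere, leave a Brownian annulus between them. It is natural to let these holes grow further, each being an obstacle for the other, until the annulus is used up. When the speeds are equal, one gets two Voronoi cells. These cells are coded by the bijection of Miermont \cite{Mie09}, which enabled Guitter to show that the fraction of the volume lying in one cell is uniform \cite{Gui1}, as conjectured by Chapuy \cite{Cha}, and to find the law of the length of their common boundary \cite{Gui2}.

The present work deals with different speeds. The faster hole then has to go around the slower one, so that the owner of a point can no longer be read from its distances to the two sources, and no coding by labelled maps is known. The discrete version of this problem is the two-type Richardson model of H\"aggstr\"om and Pemantle \cite{HP}. On $\mathbb{Z}^d$, research has centered on whether both types can survive, and Amir, Elboim and Kozma \cite{AEK} recently proved that unequal rates forbid this. On random regular graphs, the slower type gets a vanishing fraction of the vertices \cite{ADMP}. On random triangulations, the model with a single rate is well understood: Ambj\o rn and Budd \cite{AB} computed its two-point and three-point functions, and Curien and Le Gall \cite{CLG19} showed that the associated distance is asymptotically proportional to the graph distance. We are not aware of any planar model in which the law of the territories has been determined for unequal rates.

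We now describe our results. Fix two rates $v_1,v_2>0$, normalized so that $v_1+v_2=1$. Consider a triangulation with two boundary faces, initially infected by types $1$ and $2$, and let a face of type $i$ infect each uninfected neighbor at rate $v_i$. In the end, type $i$ owns $M_i$ triangles, and the territories are separated by a simple cycle, which we call the interface. The times at which the successive edges of this cycle are crossed form a loop of positive numbers, which we call the profile.

Our main result (Theorem \ref{th-sphere}) concerns a uniform triangulation with $n$ triangles and two boundary faces of degree one. It states that the profile, with values rescaled by $n^{-1/4}$ and length rescaled by $n^{-1/2}$, converges in distribution jointly with $(M_1/n,M_2/n)$. The limit is obtained by conditioning an explicit measure $\M$ to have total volume one. Under $\M$, the profile $\gamma$ has a density proportional to
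\begin{equation}\label{intro-density}
\Big(\int\frac{\dd r}{\gamma(r)^3}\Big)^2\exp\Big(-\eta(\eta+1)\int\frac{\dd r}{\gamma(r)^2}\Big),\qquad\hbox{where }\ \eta=\frac{1}{v_1v_2}-1,
\end{equation}
with respect to the Brownian loop measure on $(0,\infty)$. Given $\gamma$, the two volumes are independent, and the $i$-th one is the volume of a Poisson forest of Brownian snakes, planted along $v_i\gamma$ with intensity $\frac23(1+v_i)$ and conditioned to have minimal label $0$. Theorem \ref{th-annulus} is the analogous statement for Boltzmann triangulations with two large boundaries. The forests are then stopped at label $0$, and their exit measures give the two perimeters.

These forests form a one-parameter family that contains familiar objects. If time is normalized as in the Bettinelli--Miermont construction of the Brownian disk \cite{BM}, the labels along the boundary of the $i$-th forest have variance $6v_i^2/(1+v_i)$ per unit time. This equals $1$ for $v_i=1/2$, as for a Voronoi cell. It tends to $3$ when $v_i\to1$, as for the Brownian disk, and to $0$ when $v_i\to0$, as for a hull.

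We also obtain explicit formulas. The limit law of $M_1/n$ has a density, so that both types get a positive fraction of the surface whatever the rates. This law is determined by a Schr\"odinger equation with two potentials of the form $1/\sinh^2$ (Proposition \ref{prop-fraction}). Given the time of first contact, the mean volumes and the mean length of the interface are rational functions of the rates (Proposition \ref{prop-means}). For instance, a type that is twice as slow as its opponent receives $8/81$ of the mean total volume.

The proofs rest on an exact formula for finite triangulations (Theorem \ref{th-exact}), which shows that the profile is a weighted random walk loop with an explicit kernel. To get it, we use the edge peeling of Budd \cite{Budd}, whose link with first-passage percolation appears in \cite{AB,BC}. The point is that every unexplored region has at most one boundary arc of each type, and that the generating function of an arc is transported by a flow in which the rate enters only as a time change. For equal rates, a Riccati equation and a mixed derivative similar to ours appear in \cite{Gui1}, where they come from labelled maps.

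Two limitations should be stated. We prove the convergence of the profile and of the volumes, but not the convergence of the territories as metric spaces. Moreover, in the case of the annulus, the perimeters are random rather than fixed.

Here is the plan of the paper. Section \ref{sec:preli} defines the model and recalls facts about triangulations, Brownian loops and Brownian snakes. The measure $\M$ is constructed in Section \ref{sec:limit}, and the exact formula is proved in Section \ref{sec:exact}. Section \ref{sec:conv} contains the two limit theorems, and Section \ref{sec:expl} is devoted to explicit computations. A Fourier estimate is deferred to the Appendix.

\section{Preliminaries}\label{sec:preli}

For $k>0$, we write $\ct_k(s)=k\coth(ks)$, and we set $\ct_0(s)=1/s$. More generally, formulas involving hyperbolic functions are extended by continuity when a parameter vanishes.

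\subsection{Triangulations with general boundaries}\label{sec:triang}

Our maps are planar and may have loops and multiple edges. Each edge has two \emph{sides}, and each side belongs to a face. A triangulation with one or two boundaries is a map with one or two distinguished faces, each having a marked side, whose other faces are triangles. Boundaries are not required to be simple or disjoint. We write $|\m|$ for the number of triangles of $\m$, and $\T(p_1,p_2)$ for the set of all triangulations with two boundaries of degrees $p_1,p_2\geq1$.

Let $W_p$ be the sum of $g^{|\m|}$ over all triangulations with one boundary of degree $p$, with $W_0=1$. This sum is finite when $0<g\leq g_c:=(12\sqrt3)^{-1/2}$, and Tutte's equation reads
\begin{equation}\label{tutte}
W_p=gW_{p+1}+\sum_{l+l'=p-2}W_lW_{l'},\qquad p\geq1.
\end{equation}
Its solution is classical \cite{BIPZ,Eyn}. Set $b_c=1/\sqrt{12}$, and define $b\in[b_c,1/2)$ and $\omega\geq0$ by
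$$b\Big(\frac14-b^2\Big)=g^2,\qquad \omega^2=6b^2-\frac12 .$$
Then $W(x)=\sum_{p\geq0}W_px^{-p-1}$ satisfies
\begin{equation}\label{psi}
\psi(x):=x-gx^2-2W(x)=-g\,(x-x_*)\sqrt{(x-x_+)(x-x_-)},
\end{equation}
where $gx_*=\frac12+b$ and $gx_\pm=\frac12-b\pm(\frac12-2b^2)^{1/2}$. We have $x_+\leq x_*$, and the series $W$ and $W'$ converge on $[x_*,\infty)$. We write $x_c$ for the value of $x_*$ when $g=g_c$, and we note that $x_*\geq x_c$.

\paragraph{A parametrization} For $s>0$, set
$$w(s)=\frac{\sinh(\omega s)}{\omega}+2b\,\frac{\cosh(\omega s)-1}{\omega^2},\qquad \xi(s)=b+\frac1{w(s)},\qquad X(s)=\frac{\frac12+\xi(s)}{g}.$$
Then $X$ is a decreasing bijection from $(0,\infty)$ onto $(x_*,\infty)$. Since $w'^2=1+4bw+\omega^2w^2$, formula \eqref{psi} gives
\begin{equation}\label{flow}
X'=\psi(X),\qquad 1-2gX=-2\xi,\qquad W(X)=\frac1{2g}\Big(\frac14-\xi^2-\xi'\Big).
\end{equation}
Define $s_0>0$ by $\ct_{\omega/2}(s_0)=b$. Then $w(s)$ is a multiple of $\cosh(\omega s+\omega s_0/2)-\cosh(\omega s_0/2)$. It follows that
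\begin{equation}\label{xi}
\xi(s)=b+\ct_{\omega/2}(s)-\ct_{\omega/2}(s+s_0),
\end{equation}
and that $w(s_1)-w(s_2)$ is a constant multiple of $\sinh(\frac\omega2(s_1-s_2))\sinh(\frac\omega2(s_1+s_2+s_0))$.

\subsection{The competition}\label{sec:compet}

Let $\m\in\T(p_1,p_2)$. At time $0$, the $i$-th boundary face has type $i$ and the triangles are uninfected. Every side of a face of type $i$ carries a Poisson clock with rate $v_i$. When this clock rings, the edge is \emph{crossed}, and the face lying on its other side receives type $i$ if it is still uninfected. Types never change. The \emph{crossing time} of an edge is the first time at which it is crossed, and $M_i$ is the final number of triangles of type $i$.

Both territories are connected in the dual map. Hence the edges whose two sides end up with different types form a simple cycle, called the \emph{interface}. We orient it with type $1$ on the left. The \emph{profile} is the list $(\tau_1,\ldots,\tau_m)$ of the crossing times of its edges, read from an edge chosen uniformly at random. We always set $\tau_{m+1}=\tau_1$.

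Given $g_1,g_2\in(0,g_c]$, the \emph{weight} of an event $E$ is $\sum_\m\E[g_1^{M_1}g_2^{M_2}\mathbf 1_E]$, where the sum is over all triangulations with the boundary degrees under consideration. An index $i\in\{1,2\}$ attached to an object of Section \ref{sec:triang} means that $g=g_i$.

\paragraph{Peeling} Let us delete each edge at its crossing time. At any given time, we are left with finitely many triangulations with boundaries, whose triangles are the uninfected ones and whose boundary sides carry types. When a boundary side of type $i$ rings, there are three possibilities.
\begin{enumerate}
\item[(a)] The other side of the edge belongs to a triangle. This triangle is infected, and the ringing side is replaced by two sides of type $i$.
\item[(b)] The other side lies on the same boundary. The component is split into two.
\item[(c)] The other side lies on another boundary. The two boundaries merge.
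\end{enumerate}
Each operation can be inverted, as in the proof of \eqref{tutte}, and by the lack of memory the competition starts afresh in the new components. The edges of the interface are those deleted in (b) or (c) whose sides have different types. Case (c) happens exactly once. From then on, every boundary consists of an arc of type $1$ followed by an arc of type $2$, where arcs may be empty. A component whose boundary consists of $l$ sides of type $i$ is entirely won by type $i$, and therefore contributes the factor $W_l(g_i)$ to all weights.

\subsection{Brownian loops and Brownian snakes}

\paragraph{Loops} Our Brownian motion has generator $\dd^2/\dd x^2$. We consider continuous paths $\gamma:[0,\zeta]\to\R$ with finite lifetime $\zeta$, with the topology of convergence of lifetimes and uniform convergence. We abbreviate $\int_0^\zeta f(\gamma(r))\,\dd r$ to $\int f(\gamma)$. If $\mathbb B_x^\zeta$ is the law of the bridge from $x$ to $x$ with duration $\zeta$, the Brownian loop measure is
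$$\mu=\int_\R\dd x\int_0^\infty\frac{\dd\zeta}{\zeta\sqrt{4\pi\zeta}}\;\mathbb B_x^\zeta .$$
Let $\n(\dd e)$ be the It\^o measure of positive excursions, normalized by $\n(1-\exp(-q\zeta))=\sqrt q$. By Vervaat's theorem, $\mu(F)=\int_\R\dd t\,\n(F(t+e))$ for every nonnegative functional $F$ that is invariant under cyclic shifts.

Let $U$ and $f$ be continuous and nonnegative on $[t,\infty)$, and let $\phi$ be a bounded positive solution of $\phi''=U\phi$ on this interval. By the Feynman--Kac formula, $\phi(r)/\phi(t)$ is the mean of $\exp(-\int U)$ for Brownian motion started at $r$ and stopped at $t$. It\^o's theory and Bismut's decomposition \cite[Chapter XII]{RY} then give
\begin{align}
\n\Big(1-\exp\Big(-\int U(t+e)\Big)\Big)&=-\frac{\phi'(t)}{\phi(t)},\label{ito}\\
\n\Big(\int f(t+e)\;\exp\Big(-\int U(t+e)\Big)\Big)&=\int_t^\infty f(r)\,\frac{\phi(r)^2}{\phi(t)^2}\,\dd r.\label{bismut}
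\end{align}

\paragraph{Snakes} Let $\N_x$ be the Brownian snake excursion measure with initial label $x>0$, normalized as in \cite{LGMD}. We write $\mathcal V$ for the duration (or volume) of the snake, $L_*$ for its minimal label, $\mathcal Z$ for its exit measure at $0$, and $\mathcal Y$ for the volume of the set of paths that do not hit $0$. For $\lambda\geq0$, set
$$u_\lambda(x)=\frac32\,k^2\Big(\frac13+\frac1{\sinh^2(kx)}\Big),\qquad k=(2\lambda)^{1/4},$$
so that $u_0(x)=3/(2x^2)$. We will use the following formulas, which come from \cite[Lemma 4.5]{CLG16}:
\begin{align}
\N_x\big(1-\mathbf 1_{\{L_*>-\sigma\}}\,e^{-\lambda\mathcal V}\big)&=u_\lambda(x+\sigma)\quad\hbox{for }\sigma\geq0,\label{snake1}\\
\N_x\big(1-e^{-z\mathcal Z-\lambda\mathcal Y}\big)&=u_\lambda(x+\sigma)\quad\hbox{if }z=u_\lambda(\sigma),\ \sigma>0.\label{snake2}
\end{align}

\section{The limiting measure}\label{sec:limit}

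Let $\gamma$ be a positive loop and set $\alpha_i=\frac23(1+v_i)$. The $i$-th \emph{forest} along $\gamma$ is a Poisson collection of snakes with intensity $\alpha_i\int_0^\zeta\dd r\,\N_{v_i\gamma(r)}$. We write $P_i^\gamma$ for its law, and we keep the notation $\mathcal V,\mathcal Z,\mathcal Y$ for the sums of these quantities over the forest, and $L_*$ for its minimal label. For $\sigma,\lambda\geq0$, set
$$H_i(\sigma,\lambda)=\exp\Big(-\alpha_i\int u_\lambda(\sigma+v_i\gamma)\Big),\qquad I_i(\sigma,\lambda)=\frac{\partial H_i}{\partial\sigma}(\sigma,\lambda).$$
By \eqref{snake1}, $H_i(\sigma,\lambda)=P_i^\gamma(e^{-\lambda\mathcal V};L_*>-\sigma)$. By \eqref{snake2},
\begin{equation}\label{size-bias}
P_i^\gamma\big(\mathcal Z\,e^{-z\mathcal Z-\lambda\mathcal Y}\big)=\frac{I_i(\sigma,\lambda)}{|u_\lambda'(\sigma)|}\qquad\hbox{if }z=u_\lambda(\sigma).
\end{equation}

The function $\lambda\mapsto I_i(0,\lambda)$ is continuous at $0$ and is a limit of Laplace transforms. Hence it is the Laplace transform of a finite measure $J_i^\gamma$ on $\R_+$. This measure is the law of $\mathcal V$ given $L_*=0$, multiplied by the density of $L_*$ at $0$.

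We claim that $J_i^\gamma$ is absolutely continuous. Indeed, $I_i(0,\lambda)$ is the product of $H_i(0,\lambda)$ and $\alpha_i\int|u_\lambda'(v_i\gamma)|$. The second factor is a Laplace transform by \eqref{snake1}. The first one is a multiple of the Laplace transform of an infinitely divisible law whose L\'evy measure is infinite and absolutely continuous, and such a law has a density \cite[Theorem 27.7]{Sato}.

\begin{definition}
The measure $\M$ on triples $(\gamma,V_1,V_2)$ is
$$\M(\dd\gamma\,\dd V_1\,\dd V_2)=\mathbf 1_{\{\min\gamma>0\}}\,\mu(\dd\gamma)\,J_1^\gamma(\dd V_1)\,J_2^\gamma(\dd V_2).$$
\end{definition}

The density of $\gamma$ under $\M$ is $I_1(0,0)I_2(0,0)$. This is proportional to \eqref{intro-density}, because $(1+v_1)v_1^{-2}+(1+v_2)v_2^{-2}=\eta(\eta+1)$.

For $\sigma=(\sigma_1,\sigma_2)$ and $\lambda=(\lambda_1,\lambda_2)$, we set $\rho^{\sigma,\lambda}(\gamma)=I_1(\sigma_1,\lambda_1)I_2(\sigma_2,\lambda_2)$ and
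\begin{equation}\label{potential}
U(t)=\alpha_1u_{\lambda_1}(\sigma_1+v_1t)+\alpha_2u_{\lambda_2}(\sigma_2+v_2t).
\end{equation}
Let $\phi$ be a positive solution of $\phi''=U\phi$ that is bounded at infinity. Then $\phi'(t)/\phi(t)$ depends on $(\sigma,t)$ only through $s_i=\sigma_i+v_it$, $i=1,2$, and we denote it by $h_\lambda(s_1,s_2)$. From now on, $\partial_i$ is the derivative with respect to $\sigma_i$, or equivalently with respect to $s_i$.

\begin{lemma}\label{lem-mass}
If $s_1,s_2>0$, we have $\n(\rho^{\sigma,\lambda}(t+e))=\partial_1\partial_2h_\lambda(s_1,s_2)$. If moreover $\lambda_1=\lambda_2=k^4/2$, then
\begin{equation}\label{h-equal}
h_\lambda(s_1,s_2)=\ct_k(s_1+s_2)-\ct_k(s_1)-\ct_k(s_2),
\end{equation}
and consequently
\begin{equation}\label{total-cont}
\mu\big(\rho^{\sigma,\lambda};\min\gamma>t\big)=\frac{k^2}{\sinh^2(k(\sigma_1+\sigma_2+t))}.
\end{equation}
\end{lemma}

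\begin{proof}
We have $\rho^{\sigma,\lambda}=\partial_1\partial_2\exp(-\int U(\gamma))$, so the first assertion is obtained by differentiating \eqref{ito}. To justify this, note that $|\partial_iU|\leq CU$ on $[t,\infty)$, locally uniformly in $\sigma$. The first derivatives and the mixed derivative of $\exp(-\int U)$ are thus locally dominated by a multiple of $1-\exp(-\int U)$, which is integrable under $\n$.

Let $h$ be the right-hand side of \eqref{h-equal}, viewed as a function of $t$. We use $\ct_k'=k^2-\ct_k^2$, the addition formula $\ct_k(s_1+s_2)(\ct_k(s_1)+\ct_k(s_2))=\ct_k(s_1)\ct_k(s_2)+k^2$, and $v_1+v_2=1$, to get
$$\frac{\dd h}{\dd t}+h^2=k^2+\frac{(1+v_1)k^2}{\sinh^2(ks_1)}+\frac{(1+v_2)k^2}{\sinh^2(ks_2)}=U.$$
Since $h<0$, the function $\exp(\int h)$ is a positive solution that is bounded at infinity, which proves \eqref{h-equal}. Then $\partial_1\partial_2h_\lambda=\ct_k''(\sigma_1+\sigma_2+t)$, and \eqref{total-cont} follows by integration.
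\end{proof}

Take $\sigma=0$ in \eqref{total-cont}, subtract the formula from its value at $k=0$, and let $t\to0$. We get, for $q\geq0$,
\begin{equation}\label{vol-law}
\M\big(1-e^{-q(V_1+V_2)}\big)=\frac{\sqrt{2q}}{3}.
\end{equation}
The map $(\gamma,V_1,V_2)\mapsto(a\gamma(\cdot/a^2),a^4V_1,a^4V_2)$ sends $\M$ to $a^2\M$. Hence
\begin{equation}\label{disint}
\M=\int_0^\infty\frac{\dd r}{3\sqrt{2\pi}\,r^{3/2}}\;\M^{(r)},
\end{equation}
where $\M^{(1)}$ is a probability measure under which $V_1+V_2=1$, and $\M^{(r)}$ is its image under the preceding map with $a=r^{1/4}$.

\section{The exact law of the interface}\label{sec:exact}

\subsection{The evolution of one type}

We first follow one type, with rate $1$ and weight $g$, between two discoveries of interface edges. An arc with $i$ sides stays unchanged during a time $t$ with probability $e^{-it}$. Case (a) of Section \ref{sec:compet} produces an arc with $i+1$ sides and a factor $g$. In case (b), the two sides of the edge enclose $l$ sides of the arc, and there are $2(i-1-l)$ ordered pairs of this kind. So the evolution of an arc is governed by the matrix $Q$ given by
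$$(QG)_i=-iG_i+gi\,G_{i+1}+\sum_{l=0}^{i-2}2(i-1-l)\,W_l\,G_{i-2-l},\qquad i\geq0.$$
Similarly, before case (c) occurs, each boundary of the component with two boundaries is governed by
$$(\wt QG)_i=i\Big(-G_i+g\,G_{i+1}+2\sum_{l=0}^{i-3}W_l\,G_{i-2-l}\Big),\qquad i\geq1,$$
with the convention $G_0=0$. The factor $2$ accounts for the choice of the piece that contains the other boundary.

Let $q_t(i,j)$ be the total weight of all finite sequences of moves that lead an arc from $i$ to $j$ sides in time $t$, and define $\wt q_t(i,j)$ in the same way from $\wt Q$. These are the minimal solutions of the backward equations $\partial_tq_t=Qq_t$ and $\partial_t\wt q_t=\wt Q\wt q_t$. They are power series in $g$ with nonnegative coefficients.

\begin{lemma}\label{lem-arc}
For $j\geq1$, $s>0$ and $t\geq0$,
\begin{align}
\sum_{i\geq0}X(s)^{-i-1}q_t(i,j)&=X(s+t)^{-j-1}\exp\Big(-2\int_s^{s+t}\xi(r)\,\dd r\Big),\label{arc}\\
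\psi(X(s))\sum_{i\geq1}X(s)^{-i-1}\wt q_t(i,j)&=\psi(X(s+t))\,X(s+t)^{-j-1}.\label{cycle}
\end{align}
\end{lemma}

\begin{proof}
Identify a sequence $(G_i)$ with the series $G(x)=\sum G_ix^{-i-1}$. The three terms of $QG$ correspond to $(xG)'$, to $-g(x^2G)'+gG_0$ and to $-2WG'$. The bracket in $\wt QG$, multiplied by $x^{-i}$ and summed over $i\geq1$, gives $-\psi G-gG_1$. Therefore
\begin{equation}\label{generators}
QG=\psi G'+(1-2gx)G+gG_0,\qquad \wt QG=(\psi G)'.
\end{equation}

We next bound the two semigroups. By \eqref{tutte}, the positive sequence $(W_i)$ is annihilated by $Q$. Its Doob transform is thus a Markov chain, and $q_t(i,j)\leq W_i/W_j$. Similarly, $C=-1/\psi$ is annihilated by $\wt Q$. Its coefficients $C_i$, $i\geq1$, are positive by \eqref{psi}, since $((x-x_+)(x-x_-))^{-1/2}$ generates the moments of an arcsine law centered at a positive point. Hence $\wt q_t(i,j)\leq C_i/C_j$. The backward equations give the same bounds for the time derivatives, with an extra factor $2i$.

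It follows that the series $G^t(x)=\sum_iq_t(i,j)x^{-i-1}$ can be differentiated term by term for $x>x_*$. Since $q_t(0,j)=0$, it satisfies $\partial_tG^t=\psi\,\partial_xG^t+(1-2gx)G^t$. By \eqref{flow}, the function
$$r\mapsto G^{t-r}(X(s+r))\exp\Big(-2\int_s^{s+r}\xi\Big)$$
is constant on $[0,t]$, which gives \eqref{arc}. In the same way, if $\wt G^t$ is the series associated with $\wt q_t(\cdot,j)$, then $r\mapsto(\psi\wt G^{t-r})(X(s+r))$ is constant, which gives \eqref{cycle}.
\end{proof}

\subsection{The profile as a weighted loop}

Fix $g_1,g_2\in(0,g_c]$ and $\sigma_1,\sigma_2\geq0$. For $t>0$, write $s_i=\sigma_i+v_it$ and set
\begin{align*}
\theta(t)&=v_1\,\xi_1(s_1)+v_2\,\xi_2(s_2),\\
S(t)&=v_1g_1\,W_2(X_2(s_2))+v_2g_2\,W_1(X_1(s_1)),\\
R(t)&=\int_t^\infty S(r)\exp\Big(-2\int_t^r\theta\Big)\dd r.
\end{align*}
Here $W_i(\cdot)$ is the function $W(\cdot)$ for $g=g_i$. Finally, define the kernel
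$$K(t,t')=R(t\vee t')\,\exp\Big(-\Big|\int_t^{t'}\theta\,\Big|\Big).$$

\begin{theorem}\label{th-exact}
On $\T(p_1,p_2)$, the weight of the event that the interface has $m$ edges and that the profile lies in $\dd\tau_1\cdots\dd\tau_m$ has a density $A_{p_1,p_2}(\tau_1,\ldots,\tau_m)$. If $\sigma_1,\sigma_2>0$ and $x_i=X_i(\sigma_i)$, then
\begin{equation}\label{exact}
\psi_1(x_1)\psi_2(x_2)\sum_{p_1,p_2\geq1}\frac{A_{p_1,p_2}(\tau_1,\ldots,\tau_m)}{x_1^{p_1+1}x_2^{p_2+1}}=\frac1m\;\partial_1\partial_2\prod_{j=1}^mK(\tau_j,\tau_{j+1}).
\end{equation}
For $\sigma_1=\sigma_2=0$, the same formula holds with the left-hand side replaced by $g_1g_2A_{1,1}(\tau_1,\ldots,\tau_m)$.
\end{theorem}

\begin{proof}
We start with triangulations having one boundary, made of $i\geq0$ sides of type $1$ followed by $j\geq0$ sides of type $2$. The interface is then a path, possibly with no edge, between the two corners where the type changes. Consider the density of the weight of the event that this path has $m$ edges, with successive crossing times $\tau_1,\ldots,\tau_m$. Let $F_m(s_1,s_2;\tau_1,\ldots,\tau_m)$ be the sum over $i,j$ of this density multiplied by $X_1(s_1)^{-i-1}X_2(s_2)^{-j-1}$. We claim that, if $s_i=\sigma_i+v_it$ and all $\tau_j>t$,
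\begin{equation}\label{path}
F_m(s_1,s_2;\tau_1-t,\ldots,\tau_m-t)=K(t,\tau_1)K(\tau_1,\tau_2)\cdots K(\tau_m,t),
\end{equation}
where the right-hand side means $K(t,t)=R(t)$ when $m=0$.

\smallskip
\noindent{\it First step.} Suppose that $m=0$. By considering the first ring, we see that the coefficients of $F_0$ are annihilated by $v_1Q_1+v_2Q_2$, where $Q_1$ acts on $i$ and $Q_2$ acts on $j$. They are equal to $W_j(g_2)$ when $i=0$, and to $W_i(g_1)$ when $j=0$. By \eqref{generators} and \eqref{flow}, the function $t\mapsto F_0(s_1,s_2)$ therefore solves
$$\frac{\dd F_0}{\dd t}-2\theta F_0+S=0.$$
This function is bounded by $\sum_{i,j}W_{i+j}(g_c)\,x_c^{-i-j-2}$, which is finite. Since $\theta\geq b_c$, the only bounded solution is $R$.

\smallskip
\noindent{\it Second step.} Let $m\geq1$, and let $\tau_r$ be the smallest of the $\tau_j$. Until the corresponding edge is crossed, the two arcs evolve with the weights $q$ attached to $g_1$ and $g_2$, run at speeds $v_1$ and $v_2$. This edge is then crossed from either side, at total rate $v_1+v_2=1$. Its deletion leaves two triangulations with arc lengths $(i',j')$ and $(i'',j'')$, where $i'+i''+1$ and $j'+j''+1$ are the current arc lengths. These two triangulations carry the first $r-1$ and the last $m-r$ edges of the interface.

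This convolution corresponds to the product of the generating functions, and it involves only nonempty arcs. We may thus apply \eqref{arc} to each type. By induction, the left-hand side of \eqref{path} equals
$$\exp\Big(-2\int_t^{\tau_r}\theta\Big)\,\big[K(\tau_r,\tau_1)\cdots K(\tau_{r-1},\tau_r)\big]\,\big[K(\tau_r,\tau_{r+1})\cdots K(\tau_m,\tau_r)\big].$$
Since $K(t,\tau)=\exp(-\int_t^{\tau_r}\theta)K(\tau_r,\tau)$ for $\tau\geq\tau_r$, we obtain \eqref{path}.

\smallskip
\noindent{\it Third step.} We return to $\T(p_1,p_2)$, and we first read the profile from its smallest value $\tau_1$. Until time $\tau_1$, the two boundaries evolve with the weights $\wt q$. Suppose that they have reached degrees $i$ and $j$. Deleting an edge shared by these boundaries gives a triangulation with arc lengths $(i-1,j-1)$, and there are $ij$ possible positions for the two marked sides.

On generating functions, this operation is the mixed derivative in the two variables. By \eqref{flow}, multiplying it by $\psi_1\psi_2$ turns it into $\partial_1\partial_2$. Hence, by \eqref{cycle}, the left-hand side of \eqref{exact} for this reading of the profile is
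\begin{equation}\label{first-contact}
\partial_1\partial_2F_{m-1}(\sigma_1+v_1\tau_1,\sigma_2+v_2\tau_1;\tau_2-\tau_1,\ldots,\tau_m-\tau_1).
\end{equation}
By \eqref{path}, this is $\partial_1\partial_2\prod_jK(\tau_j,\tau_{j+1})$. The product is invariant under cyclic shifts, so starting from a uniform edge just adds the factor $1/m$. Finally, the last assertion is obtained by letting $\sigma_i\to0$, since $\psi_i(x)\sim-g_ix^2$ as $x\to\infty$.
\end{proof}

When $g_1=g_2$, the total mass in \eqref{exact} has a simple form. For $\sigma=0$, this is the two-point function of \cite{AB}.

\begin{proposition}\label{prop-total}
Suppose that $g_1=g_2=g$, and let $t\geq0$. The sum over $m$ of the integrals of \eqref{exact} over $(t,\infty)^m$ is equal to $-\ct_{\omega/2}'(\sigma_1+\sigma_2+t+s_0)$. In particular, it is equal to $(\sigma_1+\sigma_2+t+1/b_c)^{-2}$ if $g=g_c$, and
\begin{equation}\label{count}
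g^2\sum_{\m\in\T(1,1)}g^{|\m|}=\frac{1-\omega^2}{12}.
\end{equation}
\end{proposition}

\begin{proof}
Summing $F_m$ over $m$ and integrating out the times gives $F=\sum_{i,j}W_{i+j}x^{-i-1}y^{-j-1}$, with $x=X(s_1)$ and $y=X(s_2)$. By \eqref{flow},
$$F=\frac{W(y)-W(x)}{x-y}=\frac{\xi(s_1)+\xi(s_2)}2+\frac12(\partial_1+\partial_2)\log|\xi(s_1)-\xi(s_2)|.$$
The factorization of $w(s_1)-w(s_2)$ given after \eqref{xi} shows that $\partial_1\partial_2F=\ct_{\omega/2}''(s_1+s_2+s_0)$. It remains to integrate \eqref{first-contact} over $\tau_1>t$. For \eqref{count}, we use $-\ct'_{\omega/2}(s_0)=b^2-\omega^2/4$.
\end{proof}

\section{Convergence to the limiting measure}\label{sec:conv}

\subsection{Statement of the results}

For $\ve>0$, the rescaled profile $\wh\gamma$ is the path with lifetime $12\ve^2m$ that takes the value $\ve\tau_{j+1}$ at time $12\ve^2j$, for $0\leq j\leq m$, and is linear in between. We also set
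$$\wh M_i=24\,\ve^4M_i,\qquad \wh p_i=4(\sqrt3-1)\,\ve^2p_i.$$

\begin{theorem}\label{th-sphere}
For $n$ even, run the competition on a uniform element of $\T(1,1)$ with $n$ triangles, and take $\ve=(24n)^{-1/4}$. Then the law of $(\wh\gamma,M_1/n,M_2/n)$ converges weakly to $\M^{(1)}$ as $n\to\infty$.
\end{theorem}

\begin{theorem}\label{th-annulus}
Choose a triangulation $\m$ with two boundaries, of arbitrary degrees $p_1$ and $p_2$, with probability proportional to $g_c^{|\m|}x_c^{-p_1-p_2}\exp(-\wh p_1-\wh p_2)$, and run the competition on $\m$. As $\ve\to0$, the law of $(\wh\gamma,(\wh p_1,\wh M_1),(\wh p_2,\wh M_2))$ converges weakly to the probability measure
$$16\;\mathbf 1_{\{\min\gamma>0\}}\,\mu(\dd\gamma)\prod_{i=1}^2a_i\,e^{-a_i}\,P_i^\gamma(\mathcal Z\in\dd a_i,\,\mathcal Y\in\dd V_i).$$
\end{theorem}

\subsection{Asymptotics for the kernel}

In this section, we fix $\lambda_1,\lambda_2,\sigma_1,\sigma_2,t\geq0$ such that $\sigma_i+t>0$ for $i=1,2$. We use the kernel $K$ with
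\begin{equation}\label{g-scaling}
g_i=g_c\exp(-24\lambda_i\ve^4),
\end{equation}
and with $\sigma_i$ replaced by numbers $\sigma_i^\ve\geq0$ such that $\ve\sigma_i^\ve\to\sigma_i$.

Our reference is the random walk with step density $\pi(\Delta)=\frac{b_c}2e^{-b_c|\Delta|}$, which has variance $24$. Let $\mu_\ve$ be the measure on finite sequences with density $\frac1m\prod_{j=1}^m\pi(\tau_{j+1}-\tau_j)$ on $\R^m$. The right-hand side of \eqref{exact} is the density of $\ve^2\rho_\ve\,\mu_\ve$, where
$$\rho_\ve=\ve^{-2}\;\frac{\partial_1\partial_2\prod_jK(\tau_j,\tau_{j+1})}{\prod_j\pi(\tau_{j+1}-\tau_j)}\;\geq0.$$

\begin{lemma}\label{lem-kernel}
Let $x\in\R$, and let $m=m(\ve)$ be such that $12\ve^2m\to\zeta>0$. Suppose that $(\tau_1,\ldots,\tau_{m+1})$ is a bridge of the reference walk from $x/\ve$ to $x/\ve$. Then the law of $\wh\gamma$ converges to $\mathbb B_x^\zeta$, and $(\rho_\ve-\rho^{\sigma,\lambda}(\wh\gamma))\mathbf 1_{\{\min\wh\gamma>t\}}$ tends to $0$ in probability.
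\end{lemma}

\begin{proof}
The first assertion is the invariance principle for bridges \cite{Lig}. For the second one, we begin with the expansion of $\xi$. We have $1-g^2/g_c^2=18(b-b_c)^2+O((b-b_c)^3)$. So, under \eqref{g-scaling} and with $k=(2\lambda_i)^{1/4}$,
$$b=b_c(1+4k^2\ve^2)+O(\ve^4),\qquad \omega=2k\ve+O(\ve^3),\qquad s_0=12\,b_c+O(\ve^2).$$
By \eqref{xi}, for every $\delta>0$, we have uniformly in $s\geq\delta$
\begin{equation}\label{xi-exp}
\xi_i(s/\ve)=b_c\big(1+8\ve^2u_{\lambda_i}(s)\big)+O(\ve^3).
\end{equation}
This expansion can be differentiated with respect to $s$ any number of times.

For $\tau>t/\ve$, write $u_i$ and $u_i'$ for the values of $u_{\lambda_i}$ and $u'_{\lambda_i}$ at $\ve\sigma_i^\ve+v_i\ve\tau$. Using \eqref{flow} and $\frac12(\frac14-b_c^2)=b_c^2$, we get, uniformly in $\tau$,
\begin{align*}
\theta(\tau)&=b_c\big(1+8\ve^2(v_1u_1+v_2u_2)\big)+O(\ve^3),\\
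S(\tau)&=b_c^2\big(1-8\ve^2(v_1u_2+v_2u_1)\big)+O(\ve^3).
\end{align*}
The derivatives of $\theta$ and $S$ are $O(\ve^3)$, and $\theta\geq b_c$. Hence
$$R(\tau)=\frac{S(\tau)}{2\theta(\tau)}+O(\ve^3)=\frac{b_c}2\big(1-8\ve^2(u_1+u_2)\big)+O(\ve^3).$$
Differentiating under the integral that defines $R$, we find in the same way that $\partial_i\log R=-8\ve^3u_i'+O(\ve^4)$. We also have $\partial_1\partial_2\log R=O(\ve^6)$, because $\partial_1\partial_2\theta=\partial_1\partial_2S=0$. Therefore, if $\tau$ and $\tau+\Delta$ are both greater than $t/\ve$,
\begin{align*}
\log\frac{K(\tau,\tau+\Delta)}{\pi(\Delta)}&=-8\ve^2\sum_{i=1}^2(1+v_ib_c|\Delta|)\,u_i+O(\ve^3(1+\Delta^2)),\\
\partial_i\log K(\tau,\tau+\Delta)&=-8\ve^3(1+v_ib_c|\Delta|)\,u_i'+O(\ve^4(1+\Delta^2)),\\
\partial_1\partial_2\log K(\tau,\tau+\Delta)&=O(\ve^6).
\end{align*}

We now sum these estimates along the bridge. Set $\Delta_j=\tau_{j+1}-\tau_j$. By the local limit theorem, each half of the bridge has a bounded density with respect to the free walk, under which $b_c|\Delta_j|$ has mean $1$. It follows that $m^{-1}\sum_j\Delta_j^2$ is tight, and that $m^{-1}\max_{r\leq m}|\sum_{j\leq r}(b_c|\Delta_j|-1)|$ tends to $0$ in probability. Since $\wh\gamma$ is tight, we may replace $b_c|\Delta_j|$ by $1$ in the resulting Riemann sums. Recalling that $8(1+v_i)=12\alpha_i$, we obtain on the event $\{\min\wh\gamma>t\}$, up to errors that vanish in probability,
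$$\sum_j\log\frac{K(\tau_j,\tau_{j+1})}{\pi(\Delta_j)}=-\int U(\wh\gamma),\qquad \frac1\ve\sum_j\partial_i\log K(\tau_j,\tau_{j+1})=-\int\partial_iU(\wh\gamma),$$
where $U$ is given by \eqref{potential}. Moreover $\ve^{-2}\sum_j\partial_1\partial_2\log K=O(\ve^2)$. The lemma follows from the identity $\partial_1\partial_2e^f=(\partial_1f\,\partial_2f+\partial_1\partial_2f)e^f$.
\end{proof}

The next proposition shows that no mass is lost in the limit. The reason is that the total masses are known exactly, both before and after passing to the limit.

\begin{proposition}\label{prop-conv}
Let $\rho_\ve^*$ be the density associated with another admissible choice of the parameters, in which $t$ is unchanged and $\lambda_1=\lambda_2=0$. Assume that $\rho_\ve\leq C\rho_\ve^*$ for some constant $C$ and all small $\ve$. Then, for every bounded continuous function $\Phi$,
$$\mu_\ve\big(\Phi(\wh\gamma)\,\rho_\ve\,;\min\wh\gamma>t\big)\xrightarrow[\ve\to0]{}\mu\big(\Phi\,\rho^{\sigma,\lambda};\min\gamma>t\big).$$
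\end{proposition}

\begin{proof}
We may assume that $0\leq\Phi\leq1$. The measure $\mu_\ve$ is the mixture over $(x,\zeta)\in\R\times\R_+$ of the laws of the bridges from $x/\ve$ with $m=\lceil\zeta/(12\ve^2)\rceil$ steps. The mixing density is $\pi^{*m}(0)/(12\ve^3m)$, which tends to $1/(\zeta\sqrt{4\pi\zeta})$. Write $\rho^*$ for the limiting density that corresponds to $\rho_\ve^*$.

We apply Lemma \ref{lem-kernel} and Fatou's lemma on the open set $\{\min\gamma>t\}$, to each of the nonnegative functions $\Phi\rho_\ve$ and $C\rho_\ve^*-\Phi\rho_\ve$. The lower limits of their integrals are at least the $\mu$-integrals of $\Phi\rho^{\sigma,\lambda}$ and $C\rho^*-\Phi\rho^{\sigma,\lambda}$ over this set. On the other hand, Proposition \ref{prop-total} and \eqref{total-cont} show that the integral of $\rho_\ve^*$ converges to that of $\rho^*$, which is finite. Hence both integrals converge to their lower bounds.
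\end{proof}

\subsection{The annulus}

\begin{proof}[Proof of Theorem \ref{th-annulus}]
Let $z_1,z_2\geq1$ and $\lambda_1,\lambda_2\in[0,1]$. Define $g_i$ by \eqref{g-scaling}, and set $x_i=x_c\exp(4(\sqrt3-1)\ve^2z_i)$. Then
$$g_1^{M_1}g_2^{M_2}x_1^{-p_1}x_2^{-p_2}=g_c^{|\m|}x_c^{-p_1-p_2}\prod_{i=1}^2\exp(-z_i\wh p_i-\lambda_i\wh M_i).$$
We have $g_ix_i-\frac12=b_c(1+8\ve^2z_i)+O(\ve^4)$ and $z_i>u_{\lambda_i}(\infty)$. By \eqref{xi-exp}, for small $\ve$ we can write $x_i=X_i(\sigma_i^\ve)$, where $\ve\sigma_i^\ve\to\sigma_i$ and $u_{\lambda_i}(\sigma_i)=z_i$. Furthermore,
$$\psi_i(x_i)=\frac{\xi_i'(\sigma_i^\ve)}{g_i}\sim\frac{8b_c}{g_c}\,\ve^3u_{\lambda_i}'(\sigma_i).$$
By Theorem \ref{th-exact}, the profile under these weights thus has density
$$c\,\ve^{-4}(1+o(1))\;\frac{\rho_\ve}{u'_{\lambda_1}(\sigma_1)\,u'_{\lambda_2}(\sigma_2)}$$
with respect to $\mu_\ve$. Here $c$ is an absolute constant, and the $o(1)$ term does not depend on the profile.

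The weights are largest when $z_i=1$ and $\lambda_i=0$, so that Proposition \ref{prop-conv} applies with $t=0$. Together with \eqref{size-bias}, it shows that the integral of $\Phi(\wh\gamma)$ under these weights, multiplied by $\ve^4/c$, converges to
$$\int_{\{\min\gamma>0\}}\mu(\dd\gamma)\,\Phi(\gamma)\prod_{i=1}^2P_i^\gamma\big(\mathcal Z\,e^{-z_i\mathcal Z-\lambda_i\mathcal Y}\big).$$
When $\Phi=1$, $z_i=1$ and $\lambda_i=0$, we have $\sigma_i^2=3/2$ and $|u_0'(\sigma_i)|=2/\sigma_i$, and the last quantity equals $1/16$ by \eqref{total-cont}. We conclude by the continuity theorem for Laplace transforms.
\end{proof}

\subsection{The sphere}

To fix the number of triangles, we need two facts about complex values of $g$. We display the dependence of $\wt q$ on $g$ in the notation, and we postpone the proof to the Appendix.

\begin{lemma}\label{lem-fourier}
{\rm(i)} Let $a_n=g_c^{n+2}\,\mathrm{Card}\{\m\in\T(1,1):|\m|=n\}$. Then $a_n\sim(6\sqrt{3\pi})^{-1}n^{-3/2}$ as $n\to\infty$ along even integers.

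\noindent{\rm(ii)} There exist $C,c>0$ such that, for all $s\geq1$, $j\geq1$ and $|\vartheta|\leq\pi$,
$$\big|\wt q_s(1,j;g_ce^{\ii\vartheta/2})\big|\leq C\exp(-c\,|\vartheta|^{1/4}s)\;\wt q_s(1,j;g_c).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th-sphere}]
Let $t>0$, and let $\Phi$ be a continuous function with values in $[0,1]$ that vanishes on $\{\min\gamma\leq t\}$. We apply Theorem \ref{th-exact} and Proposition \ref{prop-conv} with $\sigma_i^\ve=0$. The required domination holds because $A_{1,1}$ increases with $g_1$ and $g_2$. We get, for $\lambda_1,\lambda_2\geq0$,
\begin{equation}\label{free-conv}
\frac{g_c^2}{\ve^2}\sum_{\m\in\T(1,1)}g_c^{|\m|}\,\E\big[\Phi(\wh\gamma)\,e^{-\lambda_1\wh M_1-\lambda_2\wh M_2}\big]\xrightarrow[\ve\to0]{}\M\big(\Phi(\gamma)\,e^{-\lambda_1V_1-\lambda_2V_2}\big).
\end{equation}
By the continuity theorem, this also holds for complex $\lambda_i$ with nonnegative real parts. Fix $\lambda\geq0$. For $y\in\R$, let $\chi_\ve(y)$ and $\chi(y)$ be the two sides of \eqref{free-conv} when $\lambda_1=\lambda-\ii y$ and $\lambda_2=-\ii y$.

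Let us bound $\chi_\ve(y)$ for $|y|\leq\pi/(48\ve^4)$. If $\Phi(\wh\gamma)\neq0$, the two types have not met at time $t/\ve$. Decomposing at that time, we obtain
$$\chi_\ve(y)=\frac{g_c^2}{\ve^2}\sum_{i,j\geq1}\wt q_{v_1t/\ve}(1,i;g_1)\;\wt q_{v_2t/\ve}(1,j;g_2)\;B_{i,j},$$
where $g_1$ and $g_2$ are given by \eqref{g-scaling}, and $|B_{i,j}|\leq\sum_{\m\in\T(i,j)}g_c^{|\m|}$. We bound the first factor by its value at $g_c$, and we apply Lemma \ref{lem-fourier} (ii) to the second one, with $\vartheta=48\ve^4y$. The sum that remains is computed in Proposition \ref{prop-total} and is at most $t^{-2}$. Hence, for small $\ve$,
\begin{equation}\label{domination}
|\chi_\ve(y)|\leq C\,t^{-2}\exp(-c\,v_2t\,|y|^{1/4}).
\end{equation}

Now take $\ve=(24n)^{-1/4}$, and write $\E_n$ for the expectation in the setting of the theorem. Since $|\m|$ is even on $\T(1,1)$, the variable $\wh M_1+\wh M_2$ takes its values in $48\ve^4\mathbb Z$. Fourier inversion gives
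$$\frac{a_n}{48\,\ve^6}\;\E_n\big[\Phi(\wh\gamma)\,e^{-\lambda M_1/n}\big]=\frac1{2\pi}\int_{|y|\leq\pi/(48\ve^4)}e^{-\ii y}\chi_\ve(y)\,\dd y .$$
By \eqref{domination}, the right-hand side converges to $\frac1{2\pi}\int e^{-\ii y}\chi(y)\,\dd y$. By \eqref{disint}, $\chi$ is the Fourier transform of the function
$$r\mapsto\frac{1}{3\sqrt{2\pi}\,r^{3/2}}\;\M^{(r)}\big(\Phi(\gamma)\,e^{-\lambda V_1}\big),$$
which is continuous on $(0,\infty)$. So the limit is the value of this function at $r=1$. Lemma \ref{lem-fourier} (i) shows that $a_n/(48\ve^6)\to1/(3\sqrt{2\pi})$, and we conclude that
$$\E_n\big[\Phi(\wh\gamma)\,e^{-\lambda M_1/n}\big]\xrightarrow[n\to\infty]{}\M^{(1)}\big(\Phi(\gamma)\,e^{-\lambda V_1}\big).$$
Finally, $\M^{(1)}$ is a probability measure carried by $\{\min\gamma>0\}$. Letting $\Phi$ increase to the indicator function of this set, we see that $\limsup_n\mathbb P_n(\min\wh\gamma\leq t)\to0$ as $t\to0$. The restriction on $\Phi$ can therefore be removed, and the proof is complete.
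\end{proof}

\section{Explicit computations for the territories}\label{sec:expl}

Let $\nu$ be the law of $V_1$ under $\M^{(1)}$, which is the limit law of $M_1/n$ in Theorem \ref{th-sphere}. Recall that $h_\lambda$ is the logarithmic derivative of the bounded solution of $\phi''=U\phi$, where $U$ is given by \eqref{potential}.

\begin{proposition}\label{prop-fraction}
The law $\nu$ is absolutely continuous, and is characterized by
$$\int_0^1\sqrt{\lambda_1y+\lambda_2(1-y)}\;\nu(\dd y)=\frac3{\sqrt2}\int_0^\infty\Big(\frac2{t^3}-\partial_1\partial_2h_\lambda(v_1t,v_2t)\Big)\dd t,\qquad\lambda_1,\lambda_2\geq0.$$
\end{proposition}

\begin{proof}
The measures $J_i^\gamma$ have densities, and hence so does the pair $(V_1,V_2)$ under $\M$. This gives the first assertion. By \eqref{vol-law} and \eqref{disint}, $\M(1-e^{-\lambda_1V_1-\lambda_2V_2})$ is equal to the left-hand side multiplied by $\sqrt2/3$. By Lemma \ref{lem-mass}, it is also equal to the integral on the right-hand side. The moments of $\nu$ are obtained by expanding the left-hand side around $\lambda_1=\lambda_2$.
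\end{proof}

When $v_1=v_2$, the Riccati equation satisfied by $h_\lambda$ is, up to normalization, the one solved in \cite{Gui1}, where it leads to the uniform law. We do not know a closed form for $\nu$ when $v_1\neq v_2$. First moments can nevertheless be computed if one conditions on the time of first contact instead of the volume. Recall that $\eta=(v_1v_2)^{-1}-1\geq3$.

\begin{proposition}\label{prop-means}
Under $\M$, the variable $\min\gamma$ has density $2t^{-3}$. The conditional means of the first volume and of the length $\zeta$ of the interface are
\begin{align*}
\M(V_1\mid\min\gamma=t)&=\frac{2t^4}{15}\;\frac{(1+v_1)\,v_1^2}{(\eta-1)(2\eta-1)}\Big(\frac{6\eta+4}{2\eta-3}+\frac{1+v_2}{v_2^2}\Big),\\
\M(\zeta\mid\min\gamma=t)&=\frac{6(\eta+1)}{\eta(4\eta^2-1)}\;t^2 .
\end{align*}
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{total-cont}, and by scaling we may take $t=1$. Let $U$ and $h$ correspond to $\lambda=0$. Since $u_\lambda(x)=u_0(x)+\lambda x^2/5+o(\lambda)$, the two conditional means are of the form $\frac12\partial_1\partial_2G(v_1,v_2)$, where
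$$G(s_1,s_2)=\n\Big(\int f\;\exp\Big(-\int U\Big)\Big).$$
In this formula, $f$ and $U$ are viewed as functions of two variables, which are evaluated along $(s_1+v_1e,s_2+v_2e)$. We take $f=\alpha_1s_1^2/5$ for $V_1$, and $f=1$ for $\zeta$. Differentiating under $\n$ is legitimate, because the derivatives are locally dominated by a multiple of $\int f\exp(-(1-\delta)\int U)$. This is integrable for small $\delta$, by \eqref{bismut} and since $\eta\geq3$.

By \eqref{bismut}, $G$ solves $(v_1\partial_1+v_2\partial_2)G+2hG=-f$. It is homogeneous of degree $d+1$, where $d$ is the degree of $f$. At the point $(v_1,v_2)$, the operator $v_1\partial_1+v_2\partial_2$ multiplies a homogeneous function by its degree. At the same point, using subscripts for derivatives, we get from \eqref{h-equal} that
$$h=-\eta,\qquad h_i=v_i^{-2}-1,\qquad h_{12}=2,\qquad h_1h_2=2\eta+3.$$
Differentiating the equation for $G$ therefore yields
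\begin{align*}
(2\eta-d-1)\,G&=f,\\
(2\eta-d)\,G_i&=f_i+2h_iG,\\
(2\eta-d+1)\,G_{12}&=2h_1G_2+2h_2G_1+4G.
\end{align*}
Solving this triangular system for $d=2$ and for $d=0$ gives the stated formulas.
\end{proof}

By \eqref{total-cont}, the two mean volumes add up to $2t^4/15$ whatever the rates. For $v_1=1/3$, we have $\eta=7/2$, and the shares of the two types are $8/81$ and $73/81$.

\section*{Appendix}

Here we prove Lemma \ref{lem-fourier}. The equation for $b$ is solved by
$$b=\frac1{\sqrt3}\cos\Big(\frac13\arccos\Big(-\frac{g^2}{g_c^2}\Big)\Big),$$
which is an analytic function of $g^2\in\mathbb C\setminus[g_c^2,\infty)$. Moreover, as $g^2\to g_c^2$,
\begin{equation}\label{omega-sing}
\omega^2=6b^2-\frac12\sim\sqrt{\frac23}\,\Big(1-\frac{g^2}{g_c^2}\Big)^{1/2}.
\end{equation}
Assertion (i) follows from \eqref{count}, \eqref{omega-sing} and the transfer theorem \cite[Chapter VI]{FS}.

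Let us prove (ii). Set $\beta=b+\frac12$. Letting $s\to0$ in \eqref{cycle}, and then renaming $t$ as $s$, we obtain
$$\wt q_s(1,j;g)=\frac{w'(s)}{(1+\beta w(s))^2}\,\Big(\frac{g\,w(s)}{1+\beta w(s)}\Big)^{j-1}.$$
This identity extends analytically to complex $g$ with $|g|<g_c$, apart from isolated points. The sequence $j\mapsto\wt q_s(1,j;g)$ is thus geometric, and its modulus is bounded by $\wt q_s(1,j;g_c)$. Letting $j\to\infty$, we see that the modulus of its common ratio is at most the common ratio at $g_c$. Hence
$$\frac{|\wt q_s(1,j;g)|}{\wt q_s(1,j;g_c)}\leq\frac{|\wt q_s(1,1;g)|}{\wt q_s(1,1;g_c)}\leq1.$$
By continuity, this holds whenever $|g|\leq g_c$. So it suffices to treat the case $j=1$.

Take $g^2=g_c^2e^{\ii\vartheta}$ with $0<|\vartheta|\leq\pi$. The real part of the arccosine lies in $[0,\pi]$, and we get $\mathrm{Re}\,b>b_c$. In particular $\omega^2\notin(-\infty,0]$, and we may choose $\omega$ with $\mathrm{Re}\,\omega>0$. By \eqref{omega-sing} and compactness, both $\mathrm{Re}\,\omega$ and $|\omega|$ lie between two positive constant multiples of $|\vartheta|^{1/4}$.

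The desired bound is trivial when $|\omega|s$ is at most a fixed constant $L$. Otherwise, we write
$$w(s)=\frac{(2b+\omega)e^{\omega s}-4b+(2b-\omega)e^{-\omega s}}{2\omega^2},$$
and we note that $|2b+\omega|\geq2b_c$ and $|\beta|\geq\frac12$. If $L$ is large enough, then $|1+\beta w(s)|\geq c\,|\omega|^{-2}e^{s\,\mathrm{Re}\,\omega}$ and $|w'(s)|\leq C|\omega|^{-1}e^{s\,\mathrm{Re}\,\omega}$. It follows that
$$|\wt q_s(1,1;g)|\leq C\,|\omega|^3e^{-s\,\mathrm{Re}\,\omega}.$$
On the other hand, $w(s)=s+b_cs^2$ when $g=g_c$, so that $\wt q_s(1,1;g_c)\geq c\,s^{-3}$ for $s\geq1$. The ratio of these two quantities is at most $C(|\omega|s)^3e^{-s\,\mathrm{Re}\,\omega}$, and (ii) follows. \hfill$\square$

\end{document}
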